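\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[round]{natbib}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hyp}{Hypothesis}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Gg}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Splitting, collision and coalescence of trajectories\\ in compressible time-correlated Gaussian flows}
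\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study particles carried by a rough compressible Gaussian velocity field whose Fourier modes are Ornstein--Uhlenbeck processes. The field has H\"older exponent $\alpha$, relaxation rates of order $|k|^z$ and compressibility degree $\wp$. Chaves, Gaw\k{e}dzki, Horvai, Kupiainen and Vergassola predicted that, when small eddies decorrelate quickly, the trajectories have the same phases as in Kraichnan's white-in-time model. We prove this for all $z>1$ with $\xi=2\alpha+z<2$, critical values of $\wp$ included. Trajectories split spontaneously if $\wp<d/\xi^2$. Otherwise adapted trajectories are unique and coalesce. They can collide if and only if $\wp>(d-2+\xi)/(2\xi)$. The rescaled distance between two particles converges to a power of a Bessel process, which gives Richardson's law with its constant and the limit law of the collision time. The proof applies a functional It\^o formula to an approximate solution of an infinite-dimensional resolvent equation.
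\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

In dimension $d\geq1$, we consider the ordinary differential equation
\begin{equation}\label{eq:ode}
\dot X_t=u(t,X_t),\qquad X_0=x,
\end{equation}
where $u$ is the centred Gaussian field on $\RR\times\RR^d$ with covariance
\begin{equation}\label{eq:cov}
\begin{gathered}
\EE\big[u(t,x)u(s,y)^\top\big]=c_0\int_{\RR^d}e^{ik\cdot(x-y)}\,e^{-\lambda(k)|t-s|}\,\av{k}^{-d-2\alpha}\,P(k)\,dk,\\
\lambda(k)=\av{k}^z,\qquad P(k)=\wp\,\hat k\hat k^\top+\frac{1-\wp}{d-1}\,(I-\hat k\hat k^\top).
\end{gathered}
\end{equation}
Here $c_0>0$, $\av{k}=(1+|k|^2)^{1/2}$ and $\hat k=k/|k|$. The \emph{compressibility degree} $\wp\in[0,1]$ is $0$ for a divergence-free field and $1$ for a gradient. When $d=1$ we take $\wp=1$ and $P=1$.

For $0<\alpha<1$ the field is continuous, but it is only H\"older continuous in space, of any order below $\alpha$. So \eqref{eq:ode} has solutions, and they need not be unique. In turbulent transport one adds a molecular diffusivity $\kappa>0$ and follows two particles,
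\begin{equation}\label{eq:sde}
dX^\kappa_t=u(t,X^\kappa_t)\,dt+\sqrt{2\kappa}\,dB_t,\qquad
dY^\kappa_t=u(t,Y^\kappa_t)\,dt+\sqrt{2\kappa}\,dB'_t,
\end{equation}
where $B$, $B'$ and $u$ are independent. The flow is \emph{spontaneously stochastic} if particles released from one point remain apart as $\kappa\to0$.

\subsection*{Motivation for the phase diagram problem}

The question is well understood in Kraichnan's model, where the velocity is white in time and its spatial increments have variance of order $|x-y|^\xi$, with $0<\xi<2$. The distance between two particles is then a one-dimensional diffusion. \citet{GV}, \citet{EVE} and \citet{LJR} found three phases, separated by
\begin{equation}\label{eq:thresholds}
\wp_1=\frac{d-2+\xi}{2\xi}\qquad\text{and}\qquad\wp_2=\frac{d}{\xi^2}.
\end{equation}
Below $\wp_1$, particles split and never meet. Between $\wp_1$ and $\wp_2$, they split and collide. Above $\wp_2$, trajectories are determined by the velocity and coalesce. See \citet{DGP} for recent results on dissipation and dispersion in this model.

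A white-in-time velocity is not a function, and it is not obvious that these phenomena survive a positive correlation time. \citet{CGHKV} used the ensemble \eqref{eq:cov}, with $z=2\beta$ in their notation, to address this question. They argued by scaling that, if small eddies decorrelate fast enough, pair dispersion at short distances is that of Kraichnan's model with $\xi=2\alpha+z$. This led them to predict the phases of the flow. In \eqref{eq:ode}, the large scales sweep a particle across an eddy of size $r$ in a time of order $r$, while the eddy lives for a time $r^z$. Decorrelation therefore dominates when $z>1$; see \citet{EB}.

The rigorous results known to us are the following. \citet{Fan02,Fan04} proved white-noise limit theorems for spatially regularised fields, and \citet{KP} studied the zero-noise limit for one particle. \citet{CHR} proved uniqueness for \eqref{eq:ode} in a class of multiscale random fields when $\alpha+z/2>1$, that is $\xi>2$, and constructed examples of non-uniqueness below this threshold. \citet{FM} obtained two-sided Richardson bounds for a different incompressible model, in which large eddies transport small ones. The closest work is that of \citet{LP}. For incompressible Ornstein--Uhlenbeck fields on the torus that decorrelate fast enough, they proved anomalous dissipation, lower bounds on particle separation and almost sure non-uniqueness for \eqref{eq:ode}. None of these results gives the transitions \eqref{eq:thresholds}, or uniqueness for some $\xi<2$.

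There are two obstacles. The separation of two particles is not a Markov process. Moreover, a compressible flow does not preserve Lebesgue measure, so there is no $L^2$ conservation law to build on.

\subsection*{Main results}

Theorem~\ref{thm:phases} establishes the three phases, with the thresholds \eqref{eq:thresholds}, for all $z>1$ and $\xi=2\alpha+z<2$. It includes $\wp=\wp_1$ and $\wp=\wp_2$, and the amplitude $c_0$ is arbitrary. Theorem~\ref{thm:bessel} shows that, at small scales, $|X_t-Y_t|^{2-\xi}$ converges to a squared Bessel process of dimension
\begin{equation}\label{eq:delta}
\delta=\frac{2\,(d-\wp\xi^2)}{(2-\xi)(1+\wp\xi)}.
\end{equation}
In the splitting phases this gives exact short-time asymptotics for all moments of the separation. To our knowledge these are new for the field \eqref{eq:cov} even when $\wp=0$. Corollary~\ref{cor:fields} draws the consequences for transported fields. A passive scalar loses energy anomalously exactly when $\wp<\wp_2$. A mass density collapses at once onto atoms exactly when $\wp\geq\wp_2$.

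\subsection*{Method of proof}

\paragraph{Functional It\^o formula.}
In the time variable, $u$ is a Gaussian Volterra process with Hurst index $\alpha/z<\frac12$. As in \citet{VZ}, we split its future into a conditional mean and an independent part, and we use It\^o calculus for functionals of the conditional mean. For integrated Volterra processes, \citet{BMM} use this calculus to compare the laws generated by two kernels, through $L^1$ distances between the kernels and between their squares. Lemma~\ref{lem:kernel} is a comparison of squared kernels of this kind, with a white-in-time field as the reference.

\paragraph{Correctors.}
The particle position enters the argument of $u$, and this feedback has to be removed. We use a change of variables $X\mapsto X+\Phi(t,X)$ in the manner of \citet{Zv}, where $\Phi$ is a polynomial in the velocity. Iterated correctors go back to the perturbed test function method of \citet{PSV}. For Gaussian flows they are used in \citet{KR} and, to correct an energy, in \citet{LP}. Here each iteration loses one derivative and gains $z>1$ derivatives, so finitely many iterations suffice.

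\paragraph{Gluing the scales.}
A single corrector would perturb the diffusion matrix by a relative amount that does not vanish on the diagonal. This is too crude at the critical values. We therefore adapt the corrector to the current distance and glue the resulting processes together. The outcome, Proposition~\ref{prop:main}, is an It\^o process that follows $X-Y$ and has Kraichnan's coefficients, up to a relative error that is a positive power of the distance.

\subsection*{Plan of the paper}
Section~\ref{sec:preamble} recalls the white-in-time computation and proves the kernel comparison. Section~\ref{sec:main} contains the hypotheses and the statements. In Section~\ref{sec:tools} we construct the correctors and the It\^o process. The theorems are proved in Section~\ref{sec:proofs}. Three routine proofs are deferred to Appendix~\ref{sec:app}.

\subsection*{Notations}
$\bullet$ We set
\[
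\xi=2\alpha+z\in(1,2),\qquad \nu=2-\xi\in(0,1),\qquad \gamma=\frac{\nu}{8}\Big(1-\frac1z\Big).
\]
Note that $0<\gamma\leq\min(\nu,z-1)/8$.

\noindent$\bullet$ Constants $c,C>0$ may change from line to line. They may depend on $d,\alpha,z,\wp,c_0$, on a time horizon $T\geq1$ and on a bound $L\geq1$ for the initial positions. They never depend on $\kappa$, or on the small parameters $h,\ell,r,r_0,\eps,\eta$.

\noindent$\bullet$ For two particles $X,Y$ we write $R=X-Y$. We denote by $\Gamma_p$ a random variable with density $v^{p-1}e^{-v}/\Gamma(p)$ on $(0,\infty)$.

\section{Preamble on the Kraichnan model}\label{sec:preamble}

Integrating \eqref{eq:cov} over positive time lags and keeping the leading behaviour at high frequency leads to the matrix and the operator
\[
S(y)=2c_0\int_{\RR^d}(1-\cos k\cdot y)\,|k|^{-d-\xi}P(k)\,dk,\qquad
\mathcal L_\kappa=\sum_{i,j}S_{ij}(y)\,\partial_i\partial_j+2\kappa\Delta .
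\]
The next computation is classical \citep{GV}. We put $D=S_{11}(e_1)>0$ and $a=\frac{d+\xi}{1+\wp\xi}-1$.

\begin{lemma}\label{lem:radial}
The function $S$ is of class $C^1$ and homogeneous of degree $\xi$. For a function $f$ of $r=|y|>0$,
\begin{equation}\label{eq:radial}
\mathcal L_\kappa f=Dr^\xi\Big(f''+\frac ar f'\Big)+2\kappa\Big(f''+\frac{d-1}{r}f'\Big).
\end{equation}
\end{lemma}

\begin{proof}
In polar coordinates, $S(y)=c\int_{\mathbb S^{d-1}}|\hat k\cdot y|^\xi P(\hat k)\,d\hat k$. By isotropy, $S(y)$ is a linear combination of $|y|^\xi I$ and $|y|^\xi\hat y\hat y^\top$. It is $C^1$ because $\xi>1$. We have $\operatorname{tr}P=1$ and $\int|\hat k_1|^{\xi+2}d\hat k=\frac{1+\xi}{d+\xi}\int|\hat k_1|^{\xi}d\hat k$. Hence
\[
\frac{\hat y^\top S(y)\hat y}{\operatorname{tr}S(y)}=\frac{\wp(1+\xi)+(1-\wp)}{d+\xi}=\frac1{1+a}.
\]
We conclude with $\nabla^2f=f''\,\hat y\hat y^\top+r^{-1}f'\,(I-\hat y\hat y^\top)$.
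\end{proof}

With $\delta$ as in \eqref{eq:delta}, we have $\delta=2(\nu-1+a)/\nu$ and
\[
\delta>0\iff\wp<\wp_2,\qquad\qquad\delta\geq2\iff\wp\leq\wp_1 .
\]
Let $c_*=D\nu^2/2$. For $y\ne0$, Lemma~\ref{lem:radial} gives
\begin{equation}\label{eq:Qgen}
\mathcal L_0|y|^\nu=c_*\delta,\qquad 2\,(\nabla|y|^\nu)^\top S(y)\,\nabla|y|^\nu=4c_*|y|^\nu .
\end{equation}
So in Kraichnan's model, and away from zero, the $\nu$-th power of the distance solves
\begin{equation}\label{eq:besq}
dQ_t=c_*\delta\,dt+2\sqrt{c_*Q_t}\,d\beta_t,
\end{equation}
where $\beta$ is a real Brownian motion. We use the following facts \citep{RY,GY}. For $\delta>0$, equation \eqref{eq:besq} has a unique nonnegative solution. For $\delta\leq0$ the solution is unique up to its first zero, and we keep it at zero afterwards. For every $\delta<2$, the first zero of the solution with $Q_0=1$ has the law of $(D\nu^2\,\Gamma_{1-\delta/2})^{-1}$.

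In the time-correlated field, the correctors will produce a modified kernel. For a length scale $h\in(0,1]$, let
\begin{equation}\label{eq:muK}
\mu=h^{-\nu/2},\qquad K=h^{-2/\alpha},
\end{equation}
and
\[
S_h(y)=2c_0\int_{|k|\leq K}(1-\cos k\cdot y)\,\frac{\lambda(k)\,\av k^{-d-2\alpha}}{(\mu+\lambda(k)+\kappa|k|^2)^2}\,P(k)\,dk .
\]

\begin{lemma}\label{lem:kernel}
If $0\leq\kappa\leq h^\xi$ and $|y|\leq2h$, then $|S_h(y)-S(y)|\leq Ch^{\xi+\gamma}$.
\end{lemma}

\begin{proof}
The difference is at most $C\int(h^2|k|^2\wedge1)\,|k|^{-d-\xi}\,(1-m(k))\,dk$, where
\[
m(k)=\one_{|k|\leq K}\Big(\frac{\lambda(k)}{\mu+\lambda(k)+\kappa|k|^2}\Big)^2\Big(\frac{|k|}{\av k}\Big)^{d+\xi}\in[0,1].
\]
The region $|k|\leq h^{-1/2}$ contributes at most $Ch^{2-\nu/2}=Ch^{\xi+\nu/2}$. The region $|k|\geq h^{-z}$ contributes at most $Ch^{z\xi}\leq Ch^{\xi+z-1}$. In the remaining region $|k|\leq K$, and
\[
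1-m(k)\leq C\big(\mu|k|^{-z}+\kappa|k|^{2-z}+|k|^{-2}\big)\leq C\big(h^{(z-\nu)/2}+h^{\xi-z(2-z)}+h\big)\leq Ch^{(z-1)/2}.
\]
Here we used $\nu<1$, $\xi>z$ and $z(2-z)\leq1$. Finally, $\int(h^2|k|^2\wedge1)|k|^{-d-\xi}dk=Ch^\xi$.
\end{proof}

\section{Main results}\label{sec:main}

The following two hypotheses hold in the rest of the paper.

\begin{hyp}[Exponents]\label{hyp:exp}
$\alpha>0$, $z>1$ and $\xi=2\alpha+z<2$.
\end{hyp}

Let $\Hh=L^2(\RR^d;\RR^d)$, with the unitary Fourier transform. Let $\Lambda$ be the Fourier multiplier with symbol $\lambda$. Define $g^i_x\in\Hh$ by $\widehat{g^i_x}(k)=\sqrt{c_0}\,e^{-ik\cdot x}\av k^{-d/2-\alpha}P(k)^{1/2}e_i$. Given a two-sided cylindrical Wiener process $W$ on $\Hh$, set
\begin{equation}\label{eq:field}
\omega_t(\varphi)=\int_{-\infty}^t\big\langle\sqrt{2\Lambda}\,e^{-(t-s)\Lambda}\varphi,\,dW_s\big\rangle,\qquad u^i(t,x)=\omega_t(g^i_x).
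\end{equation}
Then $\EE[\omega_t(\varphi)\omega_s(\psi)]=\av{e^{-|t-s|\Lambda}\varphi,\psi}$, so $u$ has covariance \eqref{eq:cov}. We use its continuous version.

\begin{hyp}[Filtration]\label{hyp:filt}
The filtration $(\Ff_t)_{t\geq0}$ satisfies the usual conditions. The process $(W_t)_{t\leq0}$ is $\Ff_0$-measurable, and $(W_t,B_t,B'_t)_{t\geq0}$ is a cylindrical $(\Ff_t)$-Wiener process on $\Hh\oplus\RR^{2d}$.
\end{hyp}

The filtration may be larger than the one generated by the noises. The field grows sublinearly (Lemma~\ref{lem:growth}). So for $\kappa>0$, equations \eqref{eq:sde} have unique global strong solutions, by the theorem of \citet{Ve} applied conditionally on $u$.

A \emph{trajectory} is an adapted solution of \eqref{eq:ode} with a deterministic initial point. An \emph{approximating sequence} from $x$ is a sequence of adapted $C^1$ processes $X^n$ such that $X^n_0=x$ and $\sup_{t\leq T}|\dot X^n_t-u(t,X^n_t)|\to0$ in probability for every $T$. For example, one can solve \eqref{eq:ode} with $u$ mollified in space.

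\begin{theorem}[Phase diagram]\label{thm:phases}~
\begin{enumerate}
\item[(i)] \textbf{Splitting.} Let $\wp<\wp_2$. There is $\theta>0$ such that, for all $t>0$ and $L\geq1$,
\begin{equation}\label{eq:split}
\PP\big(|X^\kappa_t-Y^\kappa_t|\leq r\big)\leq C_{t,L}\,r^\theta\qquad\text{if }0<\kappa\leq r^\xi\text{ and }|X_0^\kappa|,|Y_0^\kappa|\leq L .
\end{equation}
For each $x$, almost surely, there is no interval $[0,t]$ with $t>0$ on which \eqref{eq:ode} has a unique solution.

\item[(ii)] \textbf{Uniqueness and coalescence.} Let $\wp\geq\wp_2$. For each $x$ there is exactly one trajectory $X^x$ from $x$, up to indistinguishability, and it is adapted to the completed filtration of $u$. It is the limit in probability, locally uniformly in time, of $X^\kappa$ as $\kappa\to0$ and of every approximating sequence from $x$. For each $x,y$, almost surely, $X^x$ and $X^y$ coincide after their first meeting. If $d=1$, then almost surely $X^x$ is the only solution of \eqref{eq:ode}, adapted or not.

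\item[(iii)] \textbf{Collisions.} Let $X,Y$ be trajectories from $x\neq y$, and let $T_0=\inf\{t:X_t=Y_t\}$. If $\wp\leq\wp_1$, then $T_0=\infty$ almost surely. If $\wp>\wp_1$, then for any choice of the trajectories,
\begin{equation}\label{eq:T0}
\frac{T_0}{|x-y|^{\nu}}\ \longrightarrow\ \frac{1}{D\nu^2\,\Gamma_{1-\delta/2}}\qquad\text{in law as }y\to x .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{theorem}[Bessel limit and Richardson's law]\label{thm:bessel}
Fix $r\in[0,1]$ and let $\eps\to0$. Consider \eqref{eq:sde} with bounded deterministic initial points at distance $r\eps$, and with $\kappa=\kappa_\eps>0$ such that $\kappa_\eps\eps^{-\xi}\to0$. Then $\big(\eps^{-\nu}|X^\kappa_{\eps^\nu t}-Y^\kappa_{\eps^\nu t}|^\nu\big)_{t\geq0}$ converges in law, locally uniformly, to the solution of \eqref{eq:besq} with $Q_0=r^\nu$.

If $\wp<\wp_2$ and $X^\kappa_0=Y^\kappa_0=x$, then for every $p>0$, as $t\to0$ and $\kappa\,t^{-\xi/\nu}\to0$,
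\begin{equation}\label{eq:richardson}
\frac{|X^\kappa_t-Y^\kappa_t|^\nu}{D\nu^2t}\to\Gamma_{\delta/2}\ \text{ in law},\qquad
\EE|X^\kappa_t-Y^\kappa_t|^p\sim\frac{\Gamma(\delta/2+p/\nu)}{\Gamma(\delta/2)}\,(D\nu^2t)^{p/\nu}.
\end{equation}
\end{theorem}

Consider now a passive scalar and a mass density,
\[
\partial_t\phi^\kappa+u\cdot\nabla\phi^\kappa=\kappa\Delta\phi^\kappa,\qquad
\partial_tm^\kappa+\operatorname{div}(u\,m^\kappa)=\kappa\Delta m^\kappa ,
\]
both defined by their Feynman--Kac representations.

\begin{corollary}\label{cor:fields}
Let $t>0$, let $\phi_0\in L^2(\RR^d)$ be nonzero, and let $m_0$ be a compactly supported probability density.
\begin{enumerate}
\item[(i)] If $\wp<\wp_2$, then $\limsup_{\kappa\to0}\EE\|\phi^\kappa_t\|_{L^2}^2<\|\phi_0\|_{L^2}^2$. Every limit in law of the random measures $m^\kappa_t$, as $\kappa\to0$, is almost surely atomless.
\item[(ii)] If $\wp\geq\wp_2$, then $\lim_{\kappa\to0}\EE\|\phi^\kappa_t\|_{L^2}^2=\|\phi_0\|_{L^2}^2$. The measures $m^\kappa_t$ converge weakly, in probability, to a purely atomic measure.
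\end{enumerate}
\end{corollary}

\begin{remark}~
\begin{itemize}
\item[(i)] \textbf{On the extent of the phases.} For $d=1$ the flow always coalesces. All three phases occur for $d=2$, $\xi\geq\sqrt2$, and for $d=3$, $\xi\geq\sqrt3$. For $d\geq4$ only the first phase occurs. The laws in \eqref{eq:T0} and \eqref{eq:richardson} are those of Kraichnan's model, as recalled in \citet[Section 2]{CGHKV}.
\item[(ii)] \textbf{On trajectories in the splitting phases.} Pairs of trajectories always exist on a suitable space: take a limit point in law of $(W,X^\kappa,Y^\kappa)$ as $\kappa\to0$. Theorem~\ref{thm:phases}(iii) applies to all of them.
\item[(iii)] \textbf{On what is not proved.} We do not treat $z\leq1$, a range that contains the Kolmogorov exponents $\alpha=\frac13$, $z=\frac23$. For $d\geq2$, uniqueness is proved among adapted solutions only. For $\wp<\wp_2$ we do not claim that the law of $(X^\kappa,Y^\kappa)$ has a single limit point.
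\end{itemize}
\end{remark}

\section{Preliminary tools, functional It\^o formula and correctors}\label{sec:tools}

We treat exact, perturbed and diffusive trajectories together.

\begin{definition}\label{def:pair}
Let $\ell\in(0,1)$ and let $\bar T\leq T$ be a stopping time. An \emph{$\ell$-pair with horizon $\bar T$} is a pair of continuous adapted processes $(X,Y)$, stopped at $\bar T$, with deterministic initial points of norm at most $L$, such that on $[0,\bar T]$
\[
dX_t=(u(t,X_t)+w_t)\,dt+\sqrt{2\kappa}\,dB_t,\qquad dY_t=(u(t,Y_t)+w'_t)\,dt+\sqrt{2\kappa}\,dB'_t .
\]
Here $0\leq\kappa\leq\ell^\xi$, and $w,w'$ are progressive with $|w_t|,|w'_t|\leq\ell$ for $t<\bar T$. Unless stated otherwise, $\bar T=T$.
\end{definition}

\begin{lemma}\label{lem:growth}
The variable $G=\sup_{t\leq T,\,x\in\RR^d}|u(t,x)|/(1+|x|)^{1/2}$ has moments of all orders. For every $q\geq1$ and every $\ell$-pair, $\EE\sup_{t\leq T}(|X_t|+|Y_t|)^q\leq C_q$.
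\end{lemma}

The proof is in Appendix~\ref{app:growth}.

\subsection{Orthogonal decomposition and polynomial fields}

For $s\geq0$, formula \eqref{eq:field} gives
\[
\omega_{t+s}(\varphi)=\omega_t(e^{-s\Lambda}\varphi)+\int_t^{t+s}\big\langle\sqrt{2\Lambda}\,e^{-(t+s-v)\Lambda}\varphi,\,dW_v\big\rangle .
\]
The first term is $\Ff_t$-measurable and the second is independent of $\Ff_t$. Thus $\omega_t$ encodes the conditional mean of the future field, and we use it as the state variable.

For each $t$, $\omega_t$ is an isonormal process on $\Hh$. We write $I^t_m$ for its multiple Wiener integrals and $\mathbf D$ for the corresponding Malliavin derivative \citep[Chapter 1]{Nu}. Let $\mathcal P_n$ be the space of families $F=(f_m)_{0\le m\leq n}$ of symmetric tensors $f_m\in\Hh^{\odot m}$, with $\|F\|^2=\sum_mm!\|f_m\|^2$. We identify $F$ with the stationary random field
\[
F(t,x)=\sum_{m\leq n}I^t_m(\tau_xf_m),\qquad\widehat{\tau_xf_m}(k_1,\dots,k_m)=e^{-i(k_1+\dots+k_m)\cdot x}\hat f_m(k_1,\dots,k_m).
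\]
Then $\EE|F(t,x)|^2=\|F\|^2$. Vector fields are treated componentwise. We say that $F$ is \emph{band-limited} if every $\hat f_m$ vanishes outside a bounded set. Such a field has a version that is smooth in $x$, with all spatial derivatives jointly continuous.

The operators $\nabla$ and $\Delta$ multiply $\hat f_m$ by $-i\sum_jk_j$ and by $-|\sum_jk_j|^2$. Let $\Aa$ be the operator that multiplies $\hat f_m$ by $\sum_j\lambda(k_j)$; it is minus the generator of $\omega$. For $s\geq0$, $\mu\geq1$ and $\kappa\geq0$, define
\[
\|F\|_s=\|(1+\Aa)^{s/z}F\|,\qquad\Gg=(\mu+\Aa-\kappa\Delta)^{-1},\qquad\Sigma F(t,x)=\sqrt{2\Lambda}\,\mathbf DF(t,x)\in\Hh .
\]
Let $\bar u$ be the field obtained from $u$ by keeping only the frequencies $|k|\leq K$.

\begin{lemma}\label{lem:fock}
Let $0\leq s<\alpha$ and let $F\in\mathcal P_n$ be band-limited. With constants that depend on $n$ and $s$, but not on $K$, $\mu$ or $\kappa$:
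\begin{enumerate}
\item[(i)] $\|\bar u\|_s\leq C$, and $\bar u\cdot\nabla F$ is a band-limited element of $\mathcal P_{n+1}$ with $\|\bar u\cdot\nabla F\|_s\leq C\|F\|_{s+1}$;
\item[(ii)] $\|\Gg F\|_{s+1}\leq\mu^{-(1-1/z)}\|F\|_s$ and $\|\Gg F\|_{s+z}\leq\|F\|_s$;
\item[(iii)] $\big(\EE\|\Sigma F(t,x)-\Sigma F(t,y)\|_\Hh^2\big)^{1/2}\leq C|x-y|^{s+z/2}\|F\|_{s+z}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first bound holds because $\int\av k^{2s-d-2\alpha}dk<\infty$. For $m\leq n$,
\begin{equation}\label{eq:sumk}
\Big|\sum_{j\leq m}k_j\Big|\leq n\Big(\sum_{j\leq m}\lambda(k_j)\Big)^{1/z},
\end{equation}
so $\|\nabla F\|_s\leq C\|F\|_{s+1}$. It remains to bound multiplication by $\bar u^i$. We use the product formula
\[
I_1^t(g)\,I_m^t(f)=I_{m+1}^t(g\odot f)+m\,I_{m-1}^t(g\otimes_1f),
\]
which commutes with $\tau_x$ and preserves bounded Fourier supports. For the first term, the weight is symmetric and satisfies
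\[
1+\lambda(k)+\sum_j\lambda(k_j)\leq(1+\lambda(k))\Big(1+\sum_j\lambda(k_j)\Big).
\]
For the second term, removing a variable decreases the weight, and we apply the Cauchy--Schwarz inequality in that variable. Hence $\|\bar u^i\partial_iF\|_s\leq C\|\bar u\|_s\|\nabla F\|_s$.

(ii) The symbol of $\Gg$ is positive and at most that of $(\mu+\Aa)^{-1}$. For $v\geq0$ and $p\in[0,1]$ we have $(1+v)^p/(\mu+v)\leq\mu^{p-1}$. Take $p=1/z$ and $p=1$.

(iii) Since $\mathbf DI_m^t(f)=mI_{m-1}^t(f)$, where one variable of $f$ is left free, symmetry gives $\EE\|\Sigma F(t,0)\|_\Hh^2=2\|\Aa^{1/2}F\|^2$. Apply this to $(\tau_x-\tau_y)F$. Then use \eqref{eq:sumk} and $|e^{iv}-1|\leq2|v|^p$ with $p=s+z/2<1$.
\end{proof}

\begin{proposition}[Functional It\^o formula]\label{prop:ito}
Let $F\in\mathcal P_n$ be band-limited, and let $dX_t=v_t\,dt+\sqrt{2\kappa}\,dB_t$ with $v$ progressive and locally bounded. Then
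\[
dF(t,X_t)=\big[(\kappa\Delta-\Aa)F+v_t\cdot\nabla F\big](t,X_t)\,dt+\sqrt{2\kappa}\,\nabla F(t,X_t)\cdot dB_t+\av{\Sigma F(t,X_t),dW_t}.
\]
\end{proposition}

The proof is in Appendix~\ref{app:ito}.

\subsection{The corrector at a fixed scale}

Fix $h\in(0,1]$ and $0\leq\kappa\leq h^\xi$. Take $\mu$ and $K$ as in \eqref{eq:muK}, so that $\mu^{-(1-1/z)}=h^{4\gamma}$. With $n_*=\lceil1/(2\gamma)\rceil$, define the vector fields
\[
\Phi_1=\Gg\bar u,\qquad\Phi_{n+1}=\Gg(\bar u\cdot\nabla\Phi_n),\qquad\Phi=\Phi^h=\sum_{n=1}^{n_*}\Phi_n,\qquad\Psi=\Phi-\Phi_1 .
\]
Summing the defining relations gives the approximate resolvent equation
\begin{equation}\label{eq:resolvent}
(\kappa\Delta-\Aa+\bar u\cdot\nabla)\Phi+\bar u=\mu\Phi+\bar u\cdot\nabla\Phi_{n_*}.
\end{equation}
Let $s=\max(\alpha-\gamma,0)$. By Lemma~\ref{lem:fock}(i)--(ii) and induction,
\[
\|\Phi_n\|_{s+1}\leq Ch^{4\gamma n},\qquad\|\Phi_n\|_{s+z}\leq Ch^{4\gamma(n-1)},\qquad n\leq n_* .
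\]
Also $\|u-\bar u\|\leq CK^{-\alpha}=Ch^2$. With Lemma~\ref{lem:fock}(iii) and $s+z/2\geq\xi/2-\gamma$, we obtain, for $|x-y|\leq2\sqrt d\,h$,
\begin{equation}\label{eq:L2}
\begin{gathered}
\|\nabla\Phi\|\leq Ch^{4\gamma},\qquad\|u-\bar u\|+\|\bar u\cdot\nabla\Phi_{n_*}\|\leq Ch^2,\\
\big(\EE\|\Sigma\Psi(t,x)-\Sigma\Psi(t,y)\|^2_{\Hh^d}\big)^{1/2}\leq Ch^{\xi/2+3\gamma}.
\end{gathered}
\end{equation}
These fields will be evaluated at the particle positions, whose joint law with $u$ is unknown. We therefore need bounds that are uniform in space.

\begin{lemma}\label{lem:sup}
For every $q\geq1$, with probability at least $1-C_qh^q$, the following holds for all $t\leq T$:
\begin{equation}\label{eq:good}
\begin{gathered}
|\nabla\Phi(t,x)|\leq h^{2\gamma},\qquad|(u-\bar u)(t,x)|+|\bar u\cdot\nabla\Phi_{n_*}(t,x)|\leq h,\\
\|\Sigma\Psi(t,x)-\Sigma\Psi(t,y)\|_{\Hh^d}\leq h^{\xi/2+2\gamma},\qquad\text{for all }|x|,|y|\leq1/h\text{ with }|x-y|\leq2h .
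\end{gathered}
\end{equation}
\end{lemma}

This follows from \eqref{eq:L2} and hypercontractivity; see Appendix~\ref{app:sup}.

\begin{lemma}\label{lem:onescale}
Let $(X,Y)$ be an $\ell$-pair with horizon $\bar T$, let $h\in[\ell,1]$, and put $\chi^h_t=\Phi^h(t,X_t)-\Phi^h(t,Y_t)$. On $[0,\bar T]$ we have $d(R_t+\chi^h_t)=b^h_t\,dt+dM^h_t$, where $M^h$ is a continuous local martingale. At any time at which \eqref{eq:good} holds, $|X_t|,|Y_t|\leq1/h$ and $|R_t|\leq2h$, we have
\begin{equation}\label{eq:onescale}
|\chi^h_t|\leq2h^{1+2\gamma},\qquad|b^h_t|\leq Ch^{\xi-1+\gamma},\qquad\Big|\frac{d\av{M^h}_t}{dt}-2S(R_t)-4\kappa I\Big|\leq Ch^{\xi+\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:ito} and \eqref{eq:resolvent}, with all fields evaluated at $(t,X_t)$,
\begin{align*}
d(X_t+\Phi)={}&\big[\mu\Phi+\bar u\cdot\nabla\Phi_{n_*}+(I+\nabla\Phi)(u-\bar u+w_t)\big]\,dt\\
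&+\sqrt{2\kappa}\,(I+\nabla\Phi)\,dB_t+\av{\Sigma\Phi,dW_t}.
\end{align*}
We subtract the same identity for $Y$. The bound on $\chi^h$ follows from the bound on $\nabla\Phi$. Since $|w_t|,|w'_t|\leq h$, we get $|b^h_t|\leq\mu|\chi^h_t|+Ch\leq Ch^{1-\nu/2}$, and $1-\nu/2=\xi-1+\nu/2$.

Since $\kappa\leq h^\xi$, the integrals against $B$ and $B'$ contribute $4\kappa I+O(h^{\xi+2\gamma})$ to the derivative of the bracket. The integral against $W$ contributes the Gram matrix of
\[
\big[\Sigma\Phi_1(t,X_t)-\Sigma\Phi_1(t,Y_t)\big]+\big[\Sigma\Psi(t,X_t)-\Sigma\Psi(t,Y_t)\big]\in\Hh^d .
\]
The field $\Sigma\Phi^i_1(t,x)$ is deterministic, with Fourier transform $\one_{|k|\leq K}\sqrt{2\lambda}\,(\mu+\lambda+\kappa|k|^2)^{-1}\widehat{g^i_x}$. So the first difference has Gram matrix exactly $2S_h(R_t)$. By Lemma~\ref{lem:kernel} this equals $2S(R_t)+O(h^{\xi+\gamma})$, and in particular the first difference has norm $O(h^{\xi/2})$. The second difference has norm at most $h^{\xi/2+2\gamma}$.
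\end{proof}

\subsection{Comparison with the Kraichnan diffusion at all small scales}

\begin{proposition}\label{prop:main}
There is $r_*\in(0,\frac14)$ with the following property. Let $0<\ell\leq r_0\leq r_*$, let $(X,Y)$ be an $\ell$-pair with horizon $\bar T$, let $\sigma\leq\bar T$ be a stopping time, and set
\[
\tau=\inf\{t\geq\sigma:|R_t|\geq r_0\}\wedge\bar T .
\]
There are a stopping time $\zeta\in[\sigma,\tau]$ and a continuous adapted process $(Z_t)_{t\geq\sigma}$, constant after $\zeta$ and with $Z_\sigma=R_\sigma$, such that:
\begin{enumerate}
\item[(i)] $\PP(\zeta<\tau)\leq C_qr_0^q$ for every $q\geq1$;
\item[(ii)] on $[\sigma,\zeta]$ we have $dZ_t=b_t\,dt+dM_t$, where $M$ is a continuous local martingale with
\[
d\av M_t=2\big(S(Z_t)+2\kappa I+V_t\big)\,dt;
\]
\item[(iii)] on $\{\zeta>\sigma\}$ and for $t\in[\sigma,\zeta]$, the quantity $\rho_t=|Z_t|\vee\ell$ satisfies $\rho_t\leq2r_0$ and
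\[
|Z_t-R_t|\leq C\rho_t^{1+\gamma}\leq\tfrac12\rho_t,\qquad|b_t|\leq C\rho_t^{\xi-1+\gamma},\qquad|V_t|\leq C\rho_t^{\xi+\gamma}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We cut time into windows on which the distance hardly changes, use one corrector on each window, and then estimate the probability that the construction fails.

\paragraph{1. The windows.}
Let $\hat\rho_t=|R_t|\vee\ell$, and let $\mathcal D$ be the finite set $\{2^{-j}r_0:j\geq0\}\cap[\ell,\infty)$. Put $t_0=\sigma$. Given $t_n$, let $h_n$ be the smallest element of $\mathcal D$ that is at least $\hat\rho_{t_n}\wedge r_0$, and put $t_{n+1}=t_n+h_n^{\nu+\gamma}$. These are stopping times. Only finitely many lie in $[0,T]$, because $h_n\geq\ell$.

Let $\zeta_1$ be the first time at which $|X_t|\vee|Y_t|\geq1/r_0$, or at which \eqref{eq:good} fails for some $h\in\mathcal D$. Let $\zeta_2$ be the first time $t$ such that, for some $n$, $t\in[t_n,t_{n+1}]$ and $|R_t-R_{t_n}|\geq h_n/4$. We set
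\[
\zeta=\sigma\vee(\tau\wedge\zeta_1\wedge\zeta_2).
\]
Suppose that $\zeta>\sigma$ and $t\in[t_n,t_{n+1}]\cap[\sigma,\zeta]$. Then $h_n/2<\hat\rho_{t_n}\leq h_n$, and therefore
\begin{equation}\label{eq:window}
h_n/4\leq\hat\rho_t\leq5h_n/4 .
\end{equation}
So \eqref{eq:onescale} holds at time $t$ with $h=h_n$; at $t=\zeta$ we use continuity. If $n\geq1$, applying \eqref{eq:window} on the preceding window gives $h_{n-1}\leq4\hat\rho_{t_n}\leq4h_n$.

\paragraph{2. Gluing.}
Let $J_0=-\chi^{h_0}_{t_0}$, and $J_n=\chi^{h_{n-1}}_{t_n}-\chi^{h_n}_{t_n}$ for $n\geq1$. For $t\in[t_n,t_{n+1}]\cap[\sigma,\zeta]$, define
\[
Z_t=R_t+\chi^{h_n}_t+\frac{t_{n+1}-t}{t_{n+1}-t_n}\,J_n .
\]
This process is continuous and adapted, and $Z_\sigma=R_\sigma$. On the $n$-th window,
\[
dM_t=dM^{h_n}_t,\qquad b_t=b^{h_n}_t-h_n^{-\nu-\gamma}J_n .
\]
On $\{\zeta>\sigma\}$, Step 1 gives $|J_n|\leq Ch_n^{1+2\gamma}$. Since $1-\nu=\xi-1$, it follows that
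\[
|b_t|\leq Ch_n^{\xi-1+\gamma},\qquad|Z_t-R_t|\leq Ch_n^{1+2\gamma}.
\]
For small $r_*$, the last quantity is at most $\hat\rho_t/3$. Then $\rho_t\leq2r_0$, and $\rho_t$, $\hat\rho_t$, $h_n$ are comparable. By Lemma~\ref{lem:radial}, $|S(Z_t)-S(R_t)|\leq Ch_n^{\xi-1}|Z_t-R_t|$. Together with \eqref{eq:onescale}, this proves (ii) and (iii), after decreasing $r_*$ if necessary.

\paragraph{3. The probability of failure.}
Lemmas~\ref{lem:growth} and~\ref{lem:sup} give
\[
\PP(\zeta_1<T)\leq C_qr_0^q+\sum_{h\in\mathcal D}C_qh^q\leq C_qr_0^q .
\]
Suppose that $\zeta<\tau$ and $\zeta_1\geq T$. Then $\zeta=\zeta_2$, so there is $n$ with $t_n<\zeta\leq t_{n+1}$ and $|R_\zeta-R_{t_n}|=h_n/4$. On this window, both $|Z-R|$ and $\int|b_t|\,dt$ are at most $Ch_n^{1+2\gamma}$. Hence $|M_\zeta-M_{t_n}|\geq h_n/8$ if $r_*$ is small.

The bracket of $M$, stopped at $\zeta$, grows by at most $Ch_n^{\xi+\nu+\gamma}=Ch_n^{2+\gamma}$ on the window. By the exponential martingale inequality, such an increment has probability at most $2d\exp(-ch_n^{-\gamma})$, conditionally on $\Ff_{t_n}$. For each $h\in\mathcal D$, at most $1+Th^{-\nu-\gamma}$ indices satisfy $t_n<T$ and $h_n=h$. Summing over $n$, we get
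\[
\PP(\zeta<\tau,\ \zeta_1\geq T)\leq2d\sum_{h\in\mathcal D}(1+Th^{-\nu-\gamma})\,e^{-ch^{-\gamma}}\leq C_qr_0^q.\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{thm:phases} and \ref{thm:bessel}}\label{sec:proofs}

We keep the notation of Proposition~\ref{prop:main}. For $f\in C^2(\RR^d)$, It\^o's formula shows that on $[\sigma,\zeta]$ the drift of $f(Z_t)$ is
\begin{equation}\label{eq:drift}
\mathcal L_\kappa f(Z_t)+O\big(\rho_t^{\xi-1+\gamma}|\nabla f(Z_t)|+\rho_t^{\xi+\gamma}|\nabla^2f(Z_t)|\big).
\end{equation}
The bound $|Z_t-R_t|\leq\rho_t/2$ also gives, on $[\sigma,\zeta]$,
\begin{equation}\label{eq:compare}
\tfrac12\rho_t\leq|R_t|\vee\ell\leq\tfrac32\rho_t,\qquad R_t=0\ \Rightarrow\ |Z_t|\leq\ell,\qquad|R_t|\geq2\ell\ \Rightarrow\ |Z_t|\geq\tfrac12|R_t| .
\end{equation}
We start with an a priori bound on the natural time scale.

\begin{lemma}\label{lem:apriori}
Let $\ell\leq\eps\leq r_*^2$, $r_0=\sqrt\eps$ and $\bar T=T$. Put $Z^\eps_t=\eps^{-1}Z_{\sigma+\eps^\nu t}$ and $E=\{|R_\sigma|\leq\eps\}$. For all $A>0$ and $q\geq2$,
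\[
\EE\Big[\one_E\sup_{t\leq A}|Z^\eps_t|^q\Big]\leq C_{q,A},\qquad\PP\big(E,\ \zeta<(\sigma+A\eps^\nu)\wedge T\big)\leq C_{q,A}\,\eps^q .
\]
\end{lemma}

\begin{proof}
The drift of $Z^\eps$ is at most $C(\rho/\eps)^{\xi-1}$, and the derivative of its bracket is at most $C(\rho/\eps)^\xi$. Since $\rho/\eps\leq1+|Z^\eps|$ and $1<\xi<2$, the coefficients have linear growth. The Burkholder--Davis--Gundy and Gr\"onwall inequalities give the first bound.

On the event in the second bound, either $\zeta<\tau$ or $|R_\zeta|=\sqrt\eps$. In the latter case $\sup_{t\leq A}|Z^\eps_t|\geq\eps^{-1/2}/2$ by \eqref{eq:compare}. We conclude with Proposition~\ref{prop:main}(i) and Markov's inequality, both with exponent $2q$.
\end{proof}

\subsection{Splitting: the case $\delta>0$}

\begin{lemma}\label{lem:nonconc}
Let $\delta>0$. There are $\theta_0,\eps_*\in(0,1)$ such that the solutions of \eqref{eq:sde} satisfy
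\[
\PP(|R_t|\leq r)\leq C(r/\eps)^{\nu\theta_0}+C\eps\qquad\text{whenever }0<\kappa^{1/\xi}\leq r\leq\eps\leq\eps_*\text{ and }\eps^\nu\leq t\leq T .
\]
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:main} with $\ell=\kappa^{1/\xi}$, $r_0=\sqrt\eps$ and
\[
\sigma=\inf\{s\geq t-\eps^\nu:|R_s|\leq\eps\}\wedge t .
\]
The condition $\delta>0$ means that $1-a<\nu$, and it forces $d\geq2$. Choose $p$ with $\max(0,1-a)<p<\nu$, and let $m=\nu/p>1$.

Write $\av y_\ell=(|y|^2+\ell^2)^{1/2}$ and $f(y)=\av y_\ell^p$. The radial derivatives satisfy $f'/|y|=p\av y_\ell^{p-2}$ and $f''\geq p(p-1)\av y_\ell^{p-2}$. By \eqref{eq:radial} and $\kappa=\ell^\xi$,
\[
\mathcal L_\kappa f\geq p\av y_\ell^{p-2}\big[D(p-1+a)|y|^\xi+2p\kappa\big]\geq c\av y_\ell^{p-\nu}.
\]
The error term in \eqref{eq:drift} is $O(\rho_s^{p-\nu+\gamma})$, and it is absorbed if $\eps_*$ is small. So $F_s=f(Z_s)$ has drift at least $c_1F_s^{1-m}$, and the derivative of its bracket is at most $C_1F_s^{2-m}$.

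Let $A\geq1$ and $\theta_0\in(0,1/m]$ be chosen below. For $s\in[\sigma,\zeta\wedge t]$, set
\[
H_s=r^\nu+A(t-s),\qquad v_s=F_sH_s^{-1/m},\qquad U_s=\frac{H_s^{-\theta_0}}{1+v_s}.
\]
By It\^o's formula, the drift of $U$ is at most $U_s/H_s$ times
\[
A\theta_0-\frac Am\,\frac{v}{1+v}-c_1\frac{v^{1-m}}{1+v}+C_1\frac{v^{2-m}}{(1+v)^2},\qquad v=v_s .
\]
Fix $v_0\in(0,1]$ with $C_1v_0\leq c_1/2$. For $v\leq v_0$, this expression is at most $A\theta_0-c_1/4$. For $v\geq v_0$, it is at most $A\theta_0-Av_0/(2m)+C_1v_0^{-m}$. Choose $A$ such that $Av_0/(2m)\geq C_1v_0^{-m}+c_1/4$, and then $\theta_0\leq c_1/(4A)$. Now $U$ is a positive local supermartingale, so $\EE U_{\zeta\wedge t}\leq\EE U_\sigma$.

We claim that $U_\sigma\leq\eps^{-\nu\theta_0}$. If $\sigma=t-\eps^\nu$, this follows from $H_\sigma\geq\eps^\nu$. Otherwise $|R_\sigma|\geq\eps$, and $1+v\geq v^{m\theta_0}$ gives $U_\sigma\leq F_\sigma^{-m\theta_0}\leq\eps^{-\nu\theta_0}$.

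On $\{|R_t|\leq r,\ \zeta\geq t\}$ we have $\rho_t\leq2r$ by \eqref{eq:compare}. Hence $v_t\leq C$ and $U_t\geq cr^{-\nu\theta_0}$, so this event has probability at most $C(r/\eps)^{\nu\theta_0}$. On $\{|R_t|\leq r,\ \zeta<t\}$ we have $|R_\sigma|\leq\eps$ and $\zeta<(\sigma+\eps^\nu)\wedge T$. By Lemma~\ref{lem:apriori}, this event has probability at most $C\eps$.
\end{proof}

\subsubsection*{Proof of Theorem \ref{thm:phases}(i)}
Taking $\eps=\sqrt r$ in Lemma~\ref{lem:nonconc} gives \eqref{eq:split} for small $r$, with $\theta=\nu\theta_0/2$. For the other values of $r$ we enlarge the constant.

Now start both particles at $x$, take $\kappa=1/n$ and fix $t>0$. By the sublinear growth of $u$, the paths $X^{1/n}$ and $Y^{1/n}$ are almost surely relatively compact in $C([0,t])$. Their limit points solve \eqref{eq:ode}. If \eqref{eq:ode} has a unique solution on $[0,t]$, it follows that $X^{1/n}_t-Y^{1/n}_t\to0$. By Fatou's lemma and \eqref{eq:split}, the latter event has probability at most $Cr^\theta$ for every $r>0$, so it is null. We conclude by taking the union over rational $t$. \qed

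\subsection{The Bessel limit}\label{sec:bessel}

For later use, we allow any $\delta$ and we also allow $\kappa_\eps=0$, in which case $X,Y$ are arbitrary trajectories. Take $\ell=\kappa_\eps^{1/\xi}$ if $\kappa_\eps>0$ and $\ell=\eps^2$ otherwise. Take $\sigma=0$, $T=1$ and $r_0=\sqrt\eps$, and let $R^\eps_t=\eps^{-1}R_{\eps^\nu t}$.

\subsubsection*{Limit points}
By Lemma~\ref{lem:apriori} and the linear growth of the coefficients, the processes $Z^\eps$ are tight in $C(\RR_+;\RR^d)$, and $\zeta/\eps^\nu\to\infty$ in probability. Since $\rho\leq2\sqrt\eps$, before time $\zeta/\eps^\nu$ we have
\[
|Z^\eps-R^\eps|+\eps^{1-\xi}|b|+\eps^{-\xi}|V|\leq C\eps^{\gamma/2}(1+|Z^\eps|)^2 .
\]
Here $\eps^{1-\xi}b$ is the drift of $Z^\eps$, and its bracket has derivative $2S(Z^\eps)+2\eps^{-\xi}(2\kappa_\eps I+V)$. So $R^\eps$ and $Z^\eps$ have the same limit points. Moreover, for $f\in C^\infty_c(\RR^d)$, the process $f(Z^\eps_t)-\int_0^t\mathcal L_0f(Z^\eps_s)\,ds$ is a martingale up to a term that tends to zero in $L^1$. Every limit point $\bar Z$ is therefore a continuous local martingale with bracket $2\int S(\bar Z_s)\,ds$, and $|\bar Z_0|=r$.

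Let $\bar Q=|\bar Z|^\nu$. Take a smooth nondecreasing function $\psi$ that is $0$ on $[0,1]$ and $1$ on $[2,\infty)$, and let $\varphi_n(v)=\int_0^v\psi(nv')\,dv'$. We apply It\^o's formula to the smooth function $\varphi_n(|y|^\nu)$ and use \eqref{eq:Qgen}. As $n\to\infty$, we have $\varphi_n'(v)\to\one_{v>0}$ and $v\varphi_n''(v)\to0$, pointwise and boundedly. Dominated convergence gives
\begin{equation}\label{eq:limitQ}
\bar Q_t=r^\nu+c_*\delta\int_0^t\one_{\bar Q_s>0}\,ds+N_t,\qquad\av N_t=4c_*\int_0^t\bar Q_s\,ds,
\end{equation}
where $N$ is a continuous local martingale. In particular, $\bar Q$ is a weak solution of \eqref{eq:besq} up to its first zero.

\subsubsection*{Proof of Theorem \ref{thm:bessel}}
If $\delta\leq0$, then $\bar Q$ is a nonnegative supermartingale by \eqref{eq:limitQ}. It stays at zero once it gets there, and this identifies its law.

Let $\delta>0$ and $\kappa_\eps>0$. Fix $t>0$ and $0<\eta<t^{1/\nu}$. Apply Lemma~\ref{lem:nonconc} with $(t,\eps,r)$ replaced by $(\eps^\nu t,\eps t^{1/\nu},\eta\eps)$, which is allowed for small $\eps$. It gives $\PP(|\bar Z_t|<\eta)\leq C(\eta t^{-1/\nu})^{\nu\theta_0}$. Hence $\PP(\bar Q_t=0)=0$ for every $t>0$, and by Fubini's theorem the indicator in \eqref{eq:limitQ} can be removed. So $\bar Q$ solves \eqref{eq:besq}, and its law is again identified.

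For \eqref{eq:richardson}, take $r=0$ and $\eps=t^{1/\nu}$. The solution of \eqref{eq:besq} from zero satisfies $Q_1=2c_*\Gamma_{\delta/2}$ in law, which gives the first assertion. By \eqref{eq:compare} and Lemmas~\ref{lem:growth} and~\ref{lem:apriori}, for every $q\geq2$,
\[
\EE|R^\eps_1|^q\leq C_q+\eps^{-q}\big(\EE|R_t|^{2q}\big)^{1/2}\,\PP(\zeta<\eps^\nu)^{1/2}\leq C_q .
\]
So all moments converge. \qed

\subsection{Uniqueness and coalescence: the case $\delta\leq0$}

In this subsection and the next, we apply Proposition~\ref{prop:main} only to pairs with $\kappa=0$, and we write $Q_t=|Z_t|^\nu$. By \eqref{eq:Qgen} and \eqref{eq:drift}, while $|Z_t|\geq\ell$ the drift of $\varphi(Q_t)$ is
\begin{equation}\label{eq:phiQ}
c_*\big[(\delta+\epsilon_t)\,\varphi'(Q_t)+(2+\epsilon'_t)\,Q_t\,\varphi''(Q_t)\big],\qquad|\epsilon_t|,|\epsilon'_t|\leq C_2Q_t^\gamma .
\end{equation}
Here we used $|Z_t|\leq Q_t\leq1$. We take $r_0$ so small that $C_2Q_t^\gamma\leq1$. The logarithmic cutoff in the next proof is that of \citet{YW}.

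\begin{lemma}\label{lem:stab}
Let $\delta\leq0$. For small $r_0$ and $\ell\leq r_0^4$, every $\ell$-pair with $\kappa=0$ and horizon $\bar T$ satisfies, for every stopping time $\sigma\leq\bar T$,
\[
\PP\Big(R_\sigma=0,\ \sup_{\sigma\leq t\leq\bar T}|R_t|\geq r_0\Big)\leq Cr_0+\frac{C}{r_0^\nu\log(1/\ell)} .
\]
\end{lemma}

\begin{proof}
Choose a smooth nondecreasing function $\psi$ that is $0$ on $[0,\ell^\nu]$, is $1$ on $[\ell^{\nu/2},\infty)$, and satisfies $v\psi'(v)\leq C/\log(1/\ell)$. With $A=C_2/\gamma$, define $\varphi$ by $\varphi(0)=0$ and $\varphi'(v)=\psi(v)e^{-Av^\gamma}$. The function $\varphi(|y|^\nu)$ is smooth and vanishes for $|y|\leq\ell$. The bracket in \eqref{eq:phiQ} equals
\[
e^{-AQ^\gamma}\Big[\psi(Q)\big(\delta+\epsilon-(2+\epsilon')C_2Q^\gamma\big)+(2+\epsilon')\,Q\psi'(Q)\Big]\leq\frac{C}{\log(1/\ell)} .
\]
Hence $\EE[\one_{R_\sigma=0}\,\varphi(Q_\zeta)]\leq C/\log(1/\ell)$. On the event of the lemma, either $\zeta<\tau$ or $|R_\zeta|=r_0$. In the latter case $Q_\zeta\geq(r_0/2)^\nu$, so $\varphi(Q_\zeta)\geq cr_0^\nu$. We conclude with Markov's inequality and Proposition~\ref{prop:main}(i).
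\end{proof}

\subsubsection*{Proof of Theorem \ref{thm:phases}(ii)}
Two trajectories form an $\ell$-pair for every $\ell$. Apply Lemma~\ref{lem:stab} with $\sigma=T_0\wedge T$, and let $\ell\to0$ and then $r_0\to0$. This shows that they coincide after their first meeting. In particular, there is at most one trajectory from $x$.

Let $(X^n)$ be an approximating sequence from $x$, with defects $w^n_t=\dot X^n_t-u(t,X^n_t)$. Let $\bar T$ be the minimum of $T$ and the first time at which $|w^n|\vee|w^{n'}|$ exceeds $\ell$. Stopped at $\bar T$, the processes $X^n,X^{n'}$ form an $\ell$-pair, and $\PP(\bar T<T)\to0$ as $n,n'\to\infty$. For $r\geq r_0$, Lemma~\ref{lem:stab} gives
\[
\limsup_{n,n'\to\infty}\PP\Big(\sup_{t\leq T}|X^n_t-X^{n'}_t|\geq r\Big)\leq Cr_0+\frac{C}{r_0^\nu\log(1/\ell)} .
\]
Letting $\ell\to0$ and then $r_0\to0$, we see that $(X^n)$ is Cauchy in probability. Its limit is adapted and solves \eqref{eq:ode}, since $u$ is continuous. Mollifying $u$ in space gives an approximating sequence adapted to the filtration of $u$. This proves the existence of $X^x$ and its adaptedness.

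For $\kappa>0$, the process $\tilde X=X^\kappa-\sqrt{2\kappa}B$ is $C^1$, with defect $u(t,\tilde X_t+\sqrt{2\kappa}B_t)-u(t,\tilde X_t)$. By Lemma~\ref{lem:growth} and the continuity of $u$, the defect tends to zero in probability as $\kappa\to0$, uniformly on $[0,T]$. Hence $X^\kappa\to X^x$.

If $d=1$, equation \eqref{eq:ode} has a maximal and a minimal solution. Their values at time $t$ are measurable functions of $u|_{[0,t]\times\RR}$. So both are trajectories, and they coincide. \qed

\subsection{Collisions}

\subsubsection*{Proof of Theorem \ref{thm:phases}(iii) for $\delta\geq2$}
Let $\varphi(v)=\int_v^1e^{As^\gamma}s^{-1}ds$ with $A=2C_2/\gamma$. Then $\varphi'<0$, $\varphi(0+)=\infty$ and $v\varphi''=(2C_2v^\gamma-1)\varphi'$. The drift \eqref{eq:phiQ} is
\[
c_*\varphi'(Q)\big[\delta-2+\epsilon-\epsilon'+2(2+\epsilon')C_2Q^\gamma\big]\leq0 .
\]
Let $\sigma\leq T$ be deterministic. On $\{\ell<|R_\sigma|<r_0\}$, the conditional probability given $\Ff_\sigma$ that $|Z|$ reaches $\ell$ is therefore at most $\varphi(|R_\sigma|^\nu)/\varphi(\ell^\nu)$. This tends to zero with $\ell$. By \eqref{eq:compare}, Proposition~\ref{prop:main}(i) and dominated convergence,
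\begin{equation}\label{eq:nohit}
\PP\big(0<|R_\sigma|<r_0,\ R_t=0\text{ for some }t\in[\sigma,\tau]\big)\leq Cr_0^3 .
\end{equation}
Suppose that $T_0\leq T$ and $\sup_{t\leq T}|\dot R_t|<1/r_0$. Then the event in \eqref{eq:nohit} occurs for the largest $\sigma\in\{0,r_0^2,2r_0^2,\dots\}$ with $\sigma<T_0$. A union bound gives
\[
\PP(T_0\leq T)\leq\PP\Big(\sup_{t\leq T}|\dot R_t|\geq1/r_0\Big)+Cr_0 .
\]
We let $r_0\to0$ and then $T\to\infty$. \qed

\subsubsection*{Proof of Theorem \ref{thm:phases}(iii) for $\delta<2$}
Let $\eps=|x-y|$. For $\eta\in(0,\frac12)$, let $T_\eta$ be the first time at which $|R_t|\leq\eta\eps$. By Section~\ref{sec:bessel}, every limit point of $|R^\eps|^\nu$ solves \eqref{eq:besq} from $1$ up to its first zero. Such a process reaches the level $\eta^\nu$ and crosses it immediately. So $T_\eta/\eps^\nu$ converges in law to its hitting time of $\eta^\nu$. As $\eta\to0$, this hitting time increases to the first zero, whose law is the limit in \eqref{eq:T0}. It is therefore enough to find $p>0$ such that
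\begin{equation}\label{eq:quick}
\limsup_{\eps\to0}\PP\big(T_0>T_\eta+\eta^{\nu p/2}\eps^\nu\big)\leq C\eta^{\nu p/2}.
\end{equation}

Choose $0<p<\min(1,1-\delta/2)$. Apply Proposition~\ref{prop:main} with $T=2$, $r_0=\eps$, $\ell<\eta\eps$ and $\sigma=T_\eta\wedge1$. The event $E=\{T_\eta\leq1\}$ has probability tending to $1$. Let $\pi=\inf\{t\geq\sigma:|Z_t|\leq\ell\}\wedge\zeta$. For small $\eps$, the drift of $Q^p$ on $[\sigma,\pi]$ is
\[
c_*p\,Q^{p-1}\big[\delta+\epsilon+(2+\epsilon')(p-1)\big]\leq-cQ^{p-1}\leq-c\,\eps^{\nu(p-1)} .
\]
Consequently,
\[
\EE[\one_EQ_\pi^p]+c\,\eps^{\nu(p-1)}\,\EE[\one_E(\pi-\sigma)]\leq(\eta\eps)^{\nu p}.
\]
Use Markov's inequality, \eqref{eq:compare} and Proposition~\ref{prop:main}(i). On $E$, outside an event of probability at most $C\eta^{\nu p/2}+C\eps$, we have $\zeta=\tau$, $|R_\pi|<\eps$ and $\pi-\sigma\leq\eta^{\nu p/2}\eps^\nu$. These imply $\pi<\zeta$, so $|Z_\pi|\leq\ell$ and $|R_\pi|\leq2\ell$. Thus
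\[
\PP\Big(E,\ \min_{0\leq t-\sigma\leq\eta^{\nu p/2}\eps^\nu}|R_t|>2\ell\Big)\leq C\eta^{\nu p/2}+C\eps .
\]
Letting $\ell\to0$ proves \eqref{eq:quick}. \qed

\subsection{Proof of Corollary \ref{cor:fields}}

\subsubsection*{The scalar}
We use the Lagrangian representation of the energy loss, as in \citet{GV} and \citet{DE}. We have $\phi^\kappa_t(x)=\EE[\phi_0(\check X^x_t)\,|\,u]$, where $\check X^x$ solves \eqref{eq:sde} from $x$ in the field $(s,y)\mapsto-u(t-s,y)$. This field has the same law as $u$. Let $X^\kappa,Y^\kappa$ start from $0$. By stationarity in space,
\[
\EE\|\phi^\kappa_t\|_{L^2}^2=\EE\int\phi_0(x+X^\kappa_t)\,\phi_0(x+Y^\kappa_t)\,dx=\|\phi_0\|_{L^2}^2-\tfrac12\,\EE\,\mathcal E(R_t),
\]
where $\mathcal E(y)=\|\phi_0(\cdot+y)-\phi_0\|_{L^2}^2$. The function $\mathcal E$ is bounded and continuous. It vanishes only at $0$ and tends to $2\|\phi_0\|_{L^2}^2$ at infinity. The two assertions on $\phi^\kappa$ now follow from \eqref{eq:split} and from Theorem~\ref{thm:phases}(ii).

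\subsubsection*{The density}
We have $m^\kappa_t=\int\PP(X^{\kappa,x}_t\in\cdot\,|\,u)\,m_0(x)\,dx$. If $\wp<\wp_2$, then \eqref{eq:split} gives
\[
\EE\big[(m^\kappa_t\otimes m^\kappa_t)\{|x-y|<r\}\big]\leq Cr^\theta\qquad\text{for }\kappa\leq r^\xi .
\]
By lower semicontinuity, the same bound holds for every limit in law. Letting $r\to0$ shows that the limit has no atoms.

If $\wp\geq\wp_2$, Theorem~\ref{thm:phases}(ii)--(iii) gives $\PP(X^y_t=X^x_t)\to1$ as $y\to x$. In particular, $x\mapsto X^x_t$ has a jointly measurable version. By Theorem~\ref{thm:phases}(ii) and dominated convergence, $m^\kappa_t$ converges in probability to the image of $m_0$ under this map. Let $\mathcal B_x=\{y:X^y_t=X^x_t\}$. Then
\[
\PP(|\mathcal B_x|=0)\leq\frac{1}{|B(x,r)|}\int_{B(x,r)}\PP(X^y_t\neq X^x_t)\,dy\longrightarrow0\qquad\text{as }r\to0 .
\]
By Fubini's theorem, almost surely $|\mathcal B_x|>0$ for almost every $x$. A family of disjoint sets of positive measure is countable. So, outside a null set, $x\mapsto X^x_t$ takes countably many values, and the image of $m_0$ is purely atomic. \qed

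\appendix
\section{Appendix}\label{sec:app}

We use hypercontractivity in the following form \citep[Chapter 5]{Ja}. If a Hilbert-valued random variable $F$ belongs to the Wiener chaoses of $W$ of order at most $n$, then $\|F\|_{L^q(\Omega)}\leq C_{n,q}\|F\|_{L^2(\Omega)}$ for every $q<\infty$.

\subsection{Proof of Lemma \ref{lem:growth} (on moment bounds)}\label{app:growth}

Since $2\alpha<1<z$, formula \eqref{eq:cov} gives
\begin{equation}\label{eq:holder}
\EE|u(t,x)-u(t',x')|^2\leq C\big(|t-t'|^{2\alpha/z}+|x-x'|^{2\alpha}\big).
\end{equation}
By Kolmogorov's criterion and stationarity, the supremum of $|u|$ over $[0,T]\times(j+[0,1]^d)$ has all moments, bounded independently of $j\in\mathbb Z^d$. Hence $\EE G^q\leq C_q\sum_j(1+|j|)^{-q/2}<\infty$ for $q>2d$.

Let $X^*$ and $B^*$ be the suprema of $|X|$ and $|B|$ over $[0,T]$. Then
\[
X^*\leq L+T+\sqrt2B^*+TG(1+X^*)^{1/2},
\]
so $X^*\leq C(1+B^*+G^2)$. The same argument applies to $Y$. \qed

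\subsection{Proof of Proposition \ref{prop:ito}}\label{app:ito}

We first show that, for fixed $x$,
\begin{equation}\label{eq:fixedx}
dF(t,x)=-\Aa F(t,x)\,dt+\av{\Sigma F(t,x),dW_t}.
\end{equation}
Replacing $F$ by $\tau_xF$, we may take $x=0$. Let $\varphi\in\Hh$ be band-limited. By \eqref{eq:field},
\[
d\omega_t(\varphi)=-\omega_t(\Lambda\varphi)\,dt+\av{\sqrt{2\Lambda}\varphi,dW_t}.
\]
We have $I^t_m(\varphi^{\otimes m})=\mathsf H_m(\omega_t(\varphi))$, where the Hermite polynomials with variance $\|\varphi\|^2$ satisfy $\mathsf H_m'=m\mathsf H_{m-1}$. It\^o's formula gives the martingale term in \eqref{eq:fixedx}, and the drift
\[
-m\,\mathsf H_{m-1}\,\omega_t(\Lambda\varphi)+m(m-1)\,\mathsf H_{m-2}\,\av{\varphi,\Lambda\varphi}=-m\,I^t_m\big(\Lambda\varphi\odot\varphi^{\otimes(m-1)}\big)=-I^t_m(\Aa\varphi^{\otimes m}).
\]
The first equality is the product formula. The tensors $\varphi^{\otimes m}$ with frequencies in a fixed ball span a dense subspace of the symmetric tensors with frequencies in that ball. On that space $\Aa$ and $\Sigma$ are bounded, so \eqref{eq:fixedx} holds for every band-limited $F$.

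It also holds for all spatial derivatives of $F$, since they are band-limited. Thus $F$ is a semimartingale field that is smooth in $x$, and whose local characteristics are jointly continuous together with their spatial derivatives. The It\^o--Wentzell formula \citep[Theorem 3.3.1]{Ku} allows us to substitute $X_t$ for $x$. Its cross-variation term vanishes, because the martingale part of $F$ is driven by $W$ and that of $X$ by $B$. \qed

\subsection{Proof of Lemma \ref{lem:sup}}\label{app:sup}

Write $y=x+he$, and let $p=(t,x,e)$ range over $[0,T]\times\RR^d\times[-2,2]^d$. Let $F(p)$ be one of the four fields in \eqref{eq:L2}. It belongs to the chaoses of order at most $n_*+1$. It satisfies $\|F(p)\|_{L^2(\Omega)}\leq Ch^{b}$, where $b$ is strictly larger than the corresponding exponent $b'$ in \eqref{eq:good}.

There are also $m,s_1>0$, independent of $h$ and $\kappa$, such that
\[
\|F(p)-F(p')\|_{L^2(\Omega)}\leq Ch^{-m}|p-p'|^{s_1}.
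\]
For $u-\bar u$ this follows from \eqref{eq:holder}. The other three fields are finite chaos expansions with all frequencies at most $K=h^{-2/\alpha}$. For them it follows from $\|\tau_xf-f\|\leq CK|x|\,\|f\|$ and
\[
\EE|I^t_j(f)-I^{t'}_j(f)|^2=2\,j!\,\av{f,(1-e^{-|t-t'|\Aa})f}\leq CK^z|t-t'|\,\|f\|^2 .
\]

Fix $b''\in(b',b)$. Interpolating between the two bounds on $F$ and using hypercontractivity, we find $s_2>0$ such that, for every $q$,
\[
\|F(p)-F(p')\|_{L^q(\Omega)}\leq C_qh^{b''}|p-p'|^{s_2}.
\]
For large $q$, Kolmogorov's criterion bounds by $C_qh^{b''}$ the $L^q$ norm of the supremum of $|F|$ over any set $[0,T]\times(j+[0,1]^d)\times[-2,2]^d$. The range $|x|\leq1/h$ is covered by $Ch^{-d}$ such sets. Therefore
\[
\PP\Big(\sup_{|x|\leq1/h}\ \sup_{t,e}|F|>\tfrac12h^{b'}\Big)\leq C_q\,h^{q(b''-b')-d}.
\]
Since $q$ is arbitrary, the lemma follows. \qed

\end{document}
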